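\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{introall}{Theorem \ref{thm:all}}
\newtheorem*{introupper}{Theorem \ref{thm:upper}}
\newtheorem*{introlower}{Theorem \ref{thm:lower}}
\newtheorem*{introfh}{Theorem \ref{thm:fh}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lcs}{\operatorname{lcs}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}

\title{Ordered Ramsey numbers of matchings versus triangles\\ are truly subquadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an ordered graph $G$, let $r_<(G,K_3)$ be the least $N$ such that every red/blue coloring of the pairs of $\{1,\dots,N\}$ contains a red order-preserving copy of $G$ or a blue triangle. Conlon, Fox, Lee, and Sudakov asked whether there is an $\epsilon>0$ with $r_<(M,K_3)=O(n^{2-\epsilon})$ for all ordered matchings $M$ on $n$ vertices. We prove that there is. We also show that almost every ordered matching has $r_<(M,K_3)=n^{3/2+o(1)}$, which raises the exponent in the best lower bound from $4/3$ to $3/2$. The upper bound $n^{3/2+o(1)}$ also holds for random matchings with interval chromatic number $2$, where the best previous exponent was $7/4$. As a by-product, the largest F\"uredi--Hajnal and Stanley--Wilf limits of a permutation of length $k$ are $2^{k^{1/2+o(1)}}$.
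\end{abstract}

\section{Introduction}

One of the best understood quantities in Ramsey theory is $r(K_n,K_3)$, the least $N$ such that every red/blue edge coloring of $K_N$ has a red $K_n$ or a blue triangle. Erd\H{o}s and Szekeres \cite{ES} showed that it is at most $\binom{n+1}{2}$, and Ajtai, Koml\'os, and Szemer\'edi \cite{AKS} and Kim \cite{Kim} proved that its order is $n^2/\log n$. If $K_n$ is replaced by a matching, the number becomes linear in $n$. This changes when the vertices of the matching must appear in a prescribed order.

An \emph{ordered graph} is a graph with a linear order on its vertices. For an ordered graph $G$, we write $r_<(G,K_3)$ for the least $N$ such that every red/blue coloring of the pairs of $[N]=\{1,\dots,N\}$ contains a blue triangle or a red copy of $G$ with its vertices in the given order. The general theory of such numbers was begun by Conlon, Fox, Lee, and Sudakov \cite{CFLS} and by Balko, Cibulka, Kr\'al, and Kyn\v{c}l \cite{BCKK}; see \cite{Survey} for a survey. For \emph{matchings}, meaning graphs in which all degrees equal $1$, the first of these papers gives the following.

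\begin{theorem}[Conlon, Fox, Lee, and Sudakov \cite{CFLS}]
Every ordered matching $M$ on $n$ vertices has $r_<(M,K_3)=O(n^2/\log n)$, and for every even $n$ some such matching has $r_<(M,K_3)=\Omega((n/\log n)^{4/3})$.
\end{theorem}

The upper bound is just the bound for $K_n$. Conlon, Fox, Lee, and Sudakov \cite[Problem 6.1]{CFLS} asked whether it can be lowered to $O(n^{2-\epsilon})$ for a fixed $\epsilon>0$.

Progress on this question has concerned special classes of matchings. The \emph{interval chromatic number} $\chi_<(G)$ is the least number of parts in a partition of $G$ into independent intervals. Rohatgi \cite{Rohatgi} proved the bound $n^{1+o(1)}$ for non-crossing matchings and the bound $O(n^{24/13})$ for almost all matchings with $\chi_<(M)=2$. He conjectured a power saving for almost all matchings of any fixed interval chromatic number. Balko and Poljak \cite{BP} improved $24/13$ to $7/4$, gave a lower bound of $\Omega((n/\log n)^{5/4})$ for the same random matchings, and conjectured a power saving for every matching with $\chi_<(M)=2$. Chen, Lin, and You \cite{CLY} recently raised this lower bound to $\Omega(n^{4/3}/(\log n)^{1/3})$, which was also the best lower bound known for any matching.

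Our main result answers the question of Conlon, Fox, Lee, and Sudakov, and so proves both of these conjectures. It holds for more than matchings.

\begin{introall}
There are constants $\epsilon>0$ and $c$ such that every ordered graph $G$ on $n$ vertices with maximum degree at most $n^\epsilon$ satisfies
$$r_<(G,K_3)\le cn^{2-\epsilon}.$$
\end{introall}

The value of $\epsilon$ that we obtain is very small. For random matchings we have much sharper bounds.

\begin{introupper}
Let $M$ be chosen uniformly at random, either from all ordered matchings on $[n]$ or from those with interval chromatic number $2$. Then with high probability
$$r_<(M,K_3)=O\left(\frac{n^{3/2}\log n}{\log\log n}\right).$$
\end{introupper}

\begin{introlower}
Let $M$ be chosen uniformly at random from all ordered matchings on $[n]$. Then with high probability
$$r_<(M,K_3)=\Omega\left(\frac{n^{3/2}}{(\log n)^{13/2}}\right).$$
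\end{introlower}

Thus the exponent of a typical ordered matching is exactly $3/2$. We do not determine the exponent of the worst matching, which we place between $3/2$ and $2-\epsilon$.

To state our last result, let $P$ be a $k\times k$ permutation matrix. A $0$--$1$ matrix \emph{contains} $P$ if some $k\times k$ submatrix has a one wherever $P$ does. Let $\ex_P(n)$ be the largest number of ones in an $n\times n$ matrix not containing $P$. The \emph{F\"uredi--Hajnal limit} is $c_P=\lim \ex_P(n)/n$, and the \emph{Stanley--Wilf limit} $s_P$ is the exponential growth rate of the number of $n\times n$ permutation matrices not containing $P$. Both are finite by the theorem of Marcus and Tardos \cite{MT}. Fox \cite{Fox} proved that both are always $2^{O(k)}$, and that both are $2^{\Omega(\sqrt k)}$ for some $P$. Cibulka and Kyn\v{c}l \cite{CK} improved the constant in the upper bound and obtained $2^{k^{2/3+o(1)}}$ for almost all $P$. Geneson \cite{Geneson} recently reduced the latter to $2^{O(\sqrt k(\log k)^{5/2})}$. The tool behind Theorem~\ref{thm:all} gives the exponent $1/2$ for every $P$.

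\begin{introfh}
The maxima of $c_P$ and of $s_P$ over all $k\times k$ permutation matrices $P$ are both $2^{k^{1/2+o(1)}}$.
\end{introfh}

\subsection{Roadmap}

Section~\ref{section:maps} constructs our main tool, a random increasing map whose values behave, for the purposes of greedy embedding, almost like independent random points. Section~\ref{section:all} uses it to prove Theorem~\ref{thm:all}. Section~\ref{section:random} treats random matchings and does not depend on Section~\ref{section:maps}. Section~\ref{section:matrices} proves Theorem~\ref{thm:fh}, and Section~\ref{section:future} lists what remains open.

Logarithms are to base $2$. For sets of integers, $I<J$ means that every element of $I$ is less than every element of $J$. We use two standard facts. First, let $X$ count the successes in $m$ independent trials, or in $m$ draws without replacement, where each has success probability at most $\rho$. Then $\Pr[X\ge d]\le\binom md\rho^d$ for integers $d$, and hence
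\begin{equation}\label{eq:tail}
\Pr[X\ge x]\le 2^{-x}\qquad\text{for all } x\ge 6\rho m.
\end{equation}
Second, we use this form of the Lov\'asz local lemma (see \cite[Chapter 5]{AS}). Suppose that each of finitely many events is determined by some of a family of independent variables. Suppose that for each event $A$, the probabilities of the events sharing a variable with $A$, including $A$, sum to at most $1/4$. Then with positive probability none of the events occurs.

\section{Random Increasing Maps}\label{section:maps}

Let $u=u_1\cdots u_p$ be a word over a finite set $V$, and let $\B=(B_1,\dots,B_m)$ be a sequence of subsets of $V$. A \emph{chain} is a set of pairs $(i_1,c_1),\dots,(i_s,c_s)$ with $i_1<\dots<i_s$, with $c_1<\dots<c_s$, and with $u_{i_j}\in B_{c_j}$ for all $j$. We write $\lcs(u,\B)$ for the largest size of a chain, and we put
$$\mu(\B)=\sum_{c=1}^m\frac{|B_c|}{|V|}.$$

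Chains are what obstruct the greedy embedding procedure used in \cite{CK,Rohatgi,BP}. In the next lemma, one should think of $B_c$ as the blue neighborhood of the $c$th available position, and of $A_i$ as the neighbors, already embedded, of the $i$th vertex to be placed.

\begin{lemma}\label{lemma:greedy}
Let $\B=(B_1,\dots,B_{2K})$ be subsets of $V$ such that no element lies in more than $d$ of them, and let $A_1,\dots,A_K\subseteq V$ have size at most $\Delta$. Form a word $u$ by listing the elements of $A_1$ a total of $\Delta d$ times, then doing the same for $A_2$, and so on. If $\lcs(u,\B)\le K$, then there are $c_1<\dots<c_K$ with $A_i\cap B_{c_i}=\emptyset$ for all $i$.
\end{lemma}

\begin{proof}
Go through $c=1,\dots,2K$, and at each step let $i$ be the first index for which $c_i$ is undefined. If $A_i\cap B_c=\emptyset$, set $c_i=c$. Otherwise skip $c$ and record an element of $A_i\cap B_c$. At most $\Delta d$ elements are recorded for each $i$, so the recorded elements form a subsequence of $u$. If $c_K$ is never defined, then more than $K$ values are skipped, and they give a chain of size more than $K$.
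\end{proof}

If the letters of $u$ were independent and uniform, then $\lcs(u,\B)$ would typically be at most about $\sqrt{p\mu(\B)}$, as for increasing subsequences of a random permutation. Our letters will be images under an order-preserving embedding, so they are far from independent. The goal of this section is to get nearly the same bound anyway.

Fix $\eta\in(0,1]$. Implicit constants in this section depend only on $\eta$. For a map $\psi$ and a word $w$, let $\psi(w)$ be the word obtained by applying $\psi$ to each letter.

\begin{definition}
A random strictly increasing map $\psi\colon[K]\to[L]$ is \emph{$\Lambda$-good} if, for all $p$ and $m$, every word $w$ of length $p$ over $[K]$ and every sequence $\B$ of $m$ subsets of $[L]$ satisfy
\begin{equation}\label{eq:good}
\E\left[\lcs(\psi(w),\B)^2\right]\le\Lambda\, m^\eta\, p\,\mu(\B).
\end{equation}
\end{definition}

The case $p=m=1$ shows that a $\Lambda$-good map has
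\begin{equation}\label{eq:marginal}
\Pr[\psi(k)=v]\le\Lambda/L\qquad\text{for all } k\in[K],\ v\in[L].
\end{equation}
Conversely, this bound takes care of all large $p$ and $m$. That is the purpose of the factor $m^\eta$.

\begin{lemma}\label{lemma:large}
If $\psi$ satisfies \eqref{eq:marginal}, then \eqref{eq:good} holds unless $p$ and $m$ are both less than $K^{2/\eta}$.
\end{lemma}

\begin{proof}
The size of a chain is at most $\min(p,m)$, and also at most $\sum_k|\{c:\psi(k)\in B_c\}|$. So the left side of \eqref{eq:good} is at most $\min(p,m)K\Lambda\mu(\B)$. This suffices if $m^\eta\ge K$ or $p\ge Km$. Otherwise $m<K^{1/\eta}$ and $p<K^{1+1/\eta}\le K^{2/\eta}$.
\end{proof}

The next lemma will be used three times. It concerns a word assembled from independent pieces. A long chain either takes a large share from one piece, or passes through many boxes in each of which many pieces contribute. By independence, the latter is unlikely to happen in a box where the expected contributions are small.

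Here is the setting. Let $u$ be a random word of length $p$, let $\B$ be a fixed sequence of $m$ sets, and let $\ell$ be a positive integer with $p,m<2^\ell$. Suppose that the positions $[p]$ are partitioned into \emph{classes} such that the subwords of $u$ on the different classes are independent. A \emph{box} is a product $Q=I\times S$ of intervals $I\subseteq[p]$ and $S\subseteq[m]$. Let $W_k(Q)$ be the largest size of a chain in $Q$ that uses only positions of class $k$, and let $W_k=W_k([p]\times[m])$. Let $f$ be a non-random function on boxes with
$$\sum_k\E\left[W_k(Q)^2\right]\le f(Q),\qquad\text{and put } F=f([p]\times[m]).$$
A \emph{$\sigma$-cell} is a nonempty set of the form $[m]\cap(j\sigma,(j+1)\sigma]$ with $j$ an integer. Let $T(\sigma,\lambda)$ be the largest $t$ for which there are intervals $I_1<\dots<I_t$ and $\sigma$-cells $S_1<\dots<S_t$ with $f(I_j\times S_j)\ge\lambda^2/2$ for all $j$. In sums and maxima, $\sigma$ and $\lambda$ range over the powers of two in $[1,m]$, so each takes at most $\ell$ values.

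\begin{lemma}\label{lemma:union}
In this setting, outside an event of probability at most $2^{-5\ell}\min(1,F)$ we have
\begin{equation}\label{eq:union}
\lcs(u,\B)\le 40\ell^2\max_kW_k+160\ell^4\max_{\sigma,\lambda}\lambda\,T(\sigma,\lambda).
\end{equation}
Consequently,
\begin{equation}\label{eq:unionmoment}
\E\left[\lcs(u,\B)^2\right]\le O(\ell^8)\Big(F+\sum_{\sigma,\lambda}\lambda^2\,T(\sigma,\lambda)^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $r=10\ell$ and $R=4r\ell=40\ell^2$. For a box $Q$ let $s_Q=\max(1,\sqrt{2f(Q)})$. By Markov's inequality, $\sum_k\Pr[W_k(Q)\ge s_Q]$ is at most $1/2$, and it is also at most $\sum_k\Pr[W_k\ge1]\le F$. By independence, the probability that $W_k(Q)\ge s_Q$ for at least $r$ classes is at most $\min(1/2,F)^r\le2^{1-r}\min(1,F)$. Let $\mathcal E$ be the event that this happens for some box. There are at most $2^{4\ell}$ boxes, so $\Pr[\mathcal E]\le2^{-5\ell}\min(1,F)$.

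Assume that $\mathcal E$ fails, and let $\Gamma$ be a largest chain. We may assume that each class has fewer than $|\Gamma|/R$ pairs in $\Gamma$, since otherwise \eqref{eq:union} holds. For a cell $S$, let $\Gamma_S$ consist of the pairs of $\Gamma$ with second coordinate in $S$. Call a class \emph{heavy} in $S$ if it has at least $|\Gamma_S|/R$ pairs in $\Gamma_S$. For each pair of $\Gamma$, take the largest power of two $\sigma$ such that its class is heavy in the $\sigma$-cell containing its second coordinate, and assign the pair to that $\sigma$-cell. Such a $\sigma$ exists and is less than $m$, because the class is heavy in the $1$-cell and is not heavy in $[m]$.

Call a $\sigma$-cell \emph{rich} if pairs of at least $r$ classes are assigned to it. Let $S$ be a $\sigma$-cell that is not rich, and let $S^+$ be the $2\sigma$-cell containing it. The classes assigned to $S$ are not heavy in $S^+$, so $S$ receives at most $r|\Gamma_{S^+}|/R$ pairs. Summing over all $S$ and all $\sigma$, the cells that are not rich receive at most $2\ell r|\Gamma|/R=|\Gamma|/2$ pairs. Hence the sum of $|\Gamma_S|$ over the rich cells is at least $|\Gamma|/2$.

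For a rich cell $S$, let $\lambda$ be the largest power of two not exceeding $\lceil|\Gamma_S|/R\rceil$, and let $I_S$ be the smallest interval containing the first coordinates of $\Gamma_S$. Then $|\Gamma_S|\le2R\lambda$, and at least $r$ classes have $W_k(I_S\times S)\ge\lambda$. Since $\mathcal E$ fails, $1\le\lambda<s_{I_S\times S}$, and so $f(I_S\times S)\ge\lambda^2/2$. For fixed $\sigma$, the intervals $I_S$ are disjoint and occur in the same order as the cells $S$, because $\Gamma$ is a chain. So at most $T(\sigma,\lambda)$ rich cells have given parameters $\sigma$ and $\lambda$, and
$$|\Gamma|/2\le\sum_{\sigma,\lambda}2R\lambda\,T(\sigma,\lambda)\le2R\ell^2\max_{\sigma,\lambda}\lambda\,T(\sigma,\lambda).$$
This proves \eqref{eq:union}. To get \eqref{eq:unionmoment}, note that $\E[\max_kW_k^2]\le F$, and that $\mathcal E$ contributes at most $m^2\Pr[\mathcal E]\le F$ to the expectation.
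\end{proof}

We first construct good maps with no concern for the size of $L$. The idea is to place all $K$ points at a random scale. At most scales, a set has nearly the same density in an interval as in the pieces of that interval, so the position of a point says little about its index. This is the energy argument familiar from regularity lemmas for words, as in \cite{APP}.

\begin{lemma}\label{lemma:base}
For every $K\ge2$ there are an $L\ge2K$ and an $O((\log K)^{10})$-good map from $[K]$ to $[L]$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil(2/\eta)\log K\rceil$ and $H=32K\cdot2^{6\ell}$. Let $L=(2K)^H$, and identify $[L]$ with the set of strings $[2K]^H$ in lexicographic order. Choose $j\in\{0,\dots,H-1\}$, then a string $z\in[2K]^j$ and an offset $o\in\{0,\dots,K\}$, all uniformly. Independently for each $k\in[K]$, let $\psi(k)$ be a uniformly random string that begins with $z$ followed by the symbol $k+o$. Then $\psi$ is increasing, and $\Pr[\psi(k)=v]\le\frac{2K}{K+1}\cdot\frac1L\le\frac2L$. By Lemma~\ref{lemma:large} we may assume that $p,m<2^\ell$.

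Fix $w$ and $\B$, and write $\mu=\mu(\B)$. For a prefix $y$, let $x_c(y)$ be the density of $B_c$ among the strings beginning with $y$. Along the prefixes of a uniform string, $x_c$ is a martingale that ends at the indicator of $B_c$. Its increments are orthogonal, so their mean squares sum to at most $|B_c|/L$. As $j$ is uniform,
$$\E\sum_{c=1}^m\sum_{a=1}^{2K}\big(x_c(za)-x_c(z)\big)^2\le\frac{2K\mu}{H}.$$
Call $z$ \emph{regular} if $|x_c(za)-x_c(z)|\le1/(4pm)$ for all $c$ and $a$. Then $z$ is irregular with probability at most $32Kp^2m^2\mu/H\le\mu/m^2$. So irregular $z$ contribute at most $\mu$ to the left side of \eqref{eq:good}.

Now condition on $o$ and on a regular $z$. The values $\psi(k)$ are independent, so we apply Lemma~\ref{lemma:union} with one class for each letter $k$. The quantity $W_k(I\times S)$ is at most the number of occurrences of $k$ in $I$, and at most $|\{c\in S:\psi(k)\in B_c\}|$. Multiplying these bounds shows that we may take
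$$f(I\times S)=\sum_{i\in I}\sum_{c\in S}\Pr[\psi(w_i)\in B_c\mid z,o].$$
By regularity, $f(I\times S)\le|I|\sum_{c\in S}x_c(z)+1/4$. So a box with $f(I\times S)\ge\lambda^2/2$ has $|I|\sum_{c\in S}x_c(z)\ge\lambda^2/4$. Summing square roots over the boxes counted by $T(\sigma,\lambda)$ and applying the Cauchy--Schwarz inequality gives
$$\lambda^2\,T(\sigma,\lambda)^2\le4p\sum_{c=1}^mx_c(z).$$
Averaged over all $z$ and $o$, the right side equals $4p\mu$, and $F$ averages to at most $2p\mu$. By \eqref{eq:unionmoment}, the left side of \eqref{eq:good} is $O(\ell^{10})p\mu$.
\end{proof}

The value of $L$ in this lemma is exponential in a power of $K$. To make it polynomial, we will use the lemma only for one constant $K$, and then square repeatedly. The squaring step needs a weighted form of \eqref{eq:good}.

\begin{lemma}\label{lemma:weights}
Let $\psi\colon[K]\to[L]$ be $\Lambda$-good, let $w$ be a word of length $p<2^\ell$ over $[K]$, and let $\theta>0$. Let $g_1,\dots,g_m$ be nonnegative functions on $[L]$, and put $\bar g=\frac1L\sum_c\sum_vg_c(v)$. Let $T$ be the largest $t$ for which there are intervals $I_1<\dots<I_t$ and indices $c_1<\dots<c_t$ with $\sum_{i\in I_j}g_{c_j}(\psi(w_i))\ge\theta$ for all $j$. Then
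$$\E[T^2]\le4\ell^3\Lambda\,m^\eta\,p\,\bar g/\theta.$$
\end{lemma}

\begin{proof}
Let $a$ range over $1,2,4,\dots,2^{\ell-1}$. A sequence $x_1\ge x_2\ge\dots\ge0$ with fewer than $2^\ell$ nonzero terms has sum at most $\sum_aax_a$. So if its sum is at least $\theta$, then for some $a$ it has $a$ terms that are at least $\theta/(a\ell)$.

Let $\B^a$ consist of the sets $B^a_c=\{v:g_c(v)\ge\theta/(a\ell)\}$, so that $\mu(\B^a)\le a\ell\bar g/\theta$. Define $T_a$ in the same way as $T$, but with the requirement that $\psi(w_i)\in B^a_{c_j}$ for at least $a$ positions $i\in I_j$. By the previous paragraph, $T\le\sum_aT_a$.

Form $w^a$ by keeping each position of $w$ independently with probability $1/a$. Given $\psi$, each of the $T_a$ intervals keeps one of its $a$ positions with probability at least $1-(1-1/a)^a>1/2$. So the conditional expectation of $\lcs(\psi(w^a),\B^a)$ is at least $T_a/2$. The word $w^a$ is independent of $\psi$ and has expected length $p/a$. By Jensen's inequality and \eqref{eq:good},
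$$\E[T_a^2]\le4\,\E\left[\lcs(\psi(w^a),\B^a)^2\right]\le4\Lambda m^\eta\cdot\frac pa\cdot\frac{a\ell\bar g}{\theta}.$$
The lemma follows from $T^2\le\ell\sum_aT_a^2$.
\end{proof}

\begin{lemma}\label{lemma:square}
Let $K\ge2$. If there is a $\Lambda$-good map from $[K]$ to $[L]$, then there is an $O(\Lambda^2(\log K)^{13})$-good map from $[K^2]$ to $[L^2]$.
\end{lemma}

\begin{proof}
Identify $[K^2]$ and $[L^2]$ with $[K]^2$ and $[L]^2$ in lexicographic order. Take independent copies $\xi,\xi_1,\dots,\xi_K$ of the given map, and set
$$\psi(k,k')=(\xi(k),\xi_k(k')).$$
This map is increasing, and $\psi(k,k')$ takes each value with probability at most $\Lambda^2/L^2$. By Lemma~\ref{lemma:large} we may assume that $p,m<2^\ell$, where $\ell=\lceil(4/\eta)\log K\rceil$.

Fix $w$ and $\B$, and write $\mu=\mu(\B)$. Let $\bar w$ be the word of first coordinates of $w$. For $S\subseteq[m]$ and $v\in[L]$ put
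$$g_S(v)=\frac1L\sum_{c\in S}|\{v':(v,v')\in B_c\}|.$$
Condition on $\xi$, and put position $i$ in class $\bar w_i$. The classes are independent. Applying \eqref{eq:good} to each $\xi_k$ shows that Lemma~\ref{lemma:union} holds with
$$f(I\times S)=\Lambda|S|^\eta\sum_{i\in I}g_S(\xi(\bar w_i)).$$

It remains to average \eqref{eq:unionmoment} over $\xi$. By \eqref{eq:marginal}, $\E[F]\le\Lambda^2m^\eta p\mu$. To bound $T(\sigma,\lambda)$, apply Lemma~\ref{lemma:weights} to $\xi$, the word $\bar w$, and the functions $g_S$ for the $\sigma$-cells $S$, with $\theta=\lambda^2/(2\Lambda\sigma^\eta)$. There are at most $2m/\sigma$ such functions, and $\bar g=\mu$. Therefore
$$\E\left[\lambda^2\,T(\sigma,\lambda)^2\right]\le4\ell^3\Lambda\left(\frac{2m}\sigma\right)^\eta p\mu\cdot2\Lambda\sigma^\eta\le16\ell^3\Lambda^2m^\eta p\mu.$$
Summing over the at most $\ell^2$ pairs $(\sigma,\lambda)$ gives $\E[\lcs(\psi(w),\B)^2]=O(\ell^{13})\Lambda^2m^\eta p\mu$.
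\end{proof}

Each squaring loses only a power of the logarithm of the current size, and the resulting losses in the exponent are summable.

\begin{theorem}\label{thm:maps}
For every $\eta\in(0,1]$ there is a constant $C$ such that, for all sufficiently large $K$, there is a $K^\eta$-good map from $[K]$ to $[L]$ for some $L$ with $2K\le L\le K^C$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lemma:base} to a constant $K_0$, and then apply Lemma~\ref{lemma:square} repeatedly. This gives $\Lambda_j$-good maps from $[K_j]$ to $[L_j]$, where $K_j=K_0^{2^j}$ and $L_j=L_0^{2^j}\ge2K_j$. For some $A\ge1$ depending only on $\eta$, we have $\Lambda_0\le(A\log K_0)^{10}$ and $\Lambda_{j+1}\le\Lambda_j^2(A2^j\log K_0)^{13}$. Hence
$$\frac{\log\Lambda_j}{2^j}\le10\log(A\log K_0)+13\sum_{i\ge0}\frac{i+\log(A\log K_0)}{2^{i+1}}=23\log(A\log K_0)+13.$$
Choose $K_0$ so large that the right side is at most $(\eta/2)\log K_0$. Then $\Lambda_j\le K_j^{\eta/2}$ for all $j$. Given $K\ge K_0$, pick $j$ with $K\le K_j\le K^2$ and restrict the $j$th map to $[K]$. This proves the theorem with $C=2\log L_0/\log K_0$.
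\end{proof}

\section{Arbitrary Matchings}\label{section:all}

The absence of blue triangles will be used in two ways. It bounds the blue degrees, since a blue neighborhood is a red clique. It also supplies many small red cliques, which take care of the short edges of the matching.

\begin{lemma}\label{lemma:clique}
In a coloring with no blue triangle, every vertex set $U$ with $|U|\ge2s^2$ contains a random red clique of size $s$ that includes each vertex with probability at most $2s/|U|$.
\end{lemma}

\begin{proof}
Any $s^2$ vertices contain a red $K_s$. So we can greedily find disjoint red copies of $K_s$ covering at least half of $U$. Choose one of them uniformly.
\end{proof}

\begin{lemma}\label{lemma:host}
Let $N'\ge8s^2$, and consider a coloring on $[2gN']$ with no blue triangle and with all blue degrees less than $n$. Then there are red cliques $V_1<\dots<V_g$ of size $s$ whose union induces a blue graph of maximum degree at most $16sn/N'$.
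\end{lemma}

\begin{proof}
Split the vertices into $2g$ intervals of length $N'$. Independently in each, choose a red clique of size $2s$ by Lemma~\ref{lemma:clique}. Given one of these cliques, each of its vertices has at most $4sn/N'$ blue neighbors in the other cliques in expectation. So it has more than $16sn/N'$ with probability at most $1/4$, in which case we call it bad. By Markov's inequality, each clique has at most $s$ bad vertices with probability at least $1/2$. In some outcome this holds for at least $g$ cliques. Keep $s$ vertices that are not bad from each of $g$ such cliques.
\end{proof}

We now outline the proof of the main theorem. We cut the graph into windows of $K$ vertices, where $K$ is a small power of $n$, and give each window its own region of the host. By Section~\ref{section:maps}, a window can be embedded greedily if its neighbors were embedded by good maps. The difficulty is that a greedily embedded window is no longer random, and so is of no use to its own neighbors. We avoid this conflict by choosing the regions so that no window has to play both roles. This is possible because most pairs of regions have no blue edge between them at all.

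\begin{theorem}\label{thm:all}
There are constants $\epsilon>0$ and $c$ such that every ordered graph $G$ on $n$ vertices with maximum degree at most $n^\epsilon$ satisfies $r_<(G,K_3)\le cn^{2-\epsilon}$.
\end{theorem}

\begin{proof}
Take $C$ from Theorem~\ref{thm:maps} with $\eta=0.1$, and let $\epsilon=1/(111C)$. We may assume that $n$ is large. Let $K=\lfloor n^{1/(11C)}\rfloor$, and let $\psi\colon[K]\to[L]$ be the $K^{0.1}$-good map from that theorem, so that $2K\le L\le n^{1/11}$. Set
$$\Delta=\lfloor K^{0.1}\rfloor,\qquad t=L^9,\qquad g=\left\lceil\frac n{tK}\right\rceil,\qquad s=2tL,\qquad N'=\lceil32tnK^{0.9}\rceil.$$
Then $G$ has maximum degree at most $\Delta$, and $N'\ge8s^2$ because $n\ge tL^2$. Let $N=2gN'$, which is $O(n^2K^{-0.1})=O(n^{2-\epsilon})$.

Fix a coloring on $[N]$ with no blue triangle. If some blue degree is at least $n$, there is a red $K_n$ and we are done. Otherwise Lemma~\ref{lemma:host} gives red cliques $V_1<\dots<V_g$ of size $2tL$ whose union $V$ induces a blue graph of maximum degree at most $LK^{-0.9}$. From now on we work inside $V$.

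Split each $V_i$ into $2t$ consecutive \emph{regions} of $L$ vertices. Append isolated vertices to $G$ so that it has $gtK$ vertices. Split it into consecutive \emph{windows} of $K$ vertices, and split the windows into $g$ consecutive \emph{groups} of $t$ windows.

\medskip\noindent\textbf{Choosing the regions.}
Choose independent uniform shifts $a_1,\dots,a_g\in\{0,\dots,t-1\}$, and give the $j$th window of group $i$ the $(j+a_i)$th region of $V_i$. Any increasing maps from the windows to their regions combine to an order-preserving map of $G$, under which all edges inside a group are red.

For windows $X<Y$ in different groups, write $X\to Y$ if $G$ has an edge between them and there is a blue edge between their regions. We claim that for some choice of shifts there is no path $X\to Y\to Z$.

Fix windows $X<Y<Z$ in three different groups, with $Y$ joined in $G$ to both $X$ and $Z$. A region has blue edges to at most $L^2$ regions. So, given the shift of the group of $Y$, the events $X\to Y$ and $Y\to Z$ are independent and each has probability at most $L^2/t$. A window is joined in $G$ to at most $\Delta K\le L^2$ windows, so each group is involved in at most $3tL^4$ such triples. Hence the events $X\to Y\to Z$ that depend on a given shift have total probability at most $3L^8/t=3/L$. Each event depends on three shifts and $9/L\le1/4$, so the local lemma proves the claim.

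Fix such shifts. Call $Y$ a \emph{sink} if $X\to Y$ for some $X$, and call all other windows \emph{sources}. Every arrow goes from a source to a sink. An edge of $G$ will automatically be red unless there is an arrow between its two windows.

\medskip\noindent\textbf{Embedding the sources.}
Let $d=\lceil K^{0.2}\rceil$. In the region of each sink $Y$, choose vertices $z_1<\dots<z_{2K}$ such that every vertex of $V$ has at most $d$ blue neighbors among them. A random choice works by \eqref{eq:tail}, since $d\ge6K^{-0.9}\cdot2K$ and $|V|2^{-d}<1$. Let $\B^Y$ be the sequence of blue neighborhoods of $z_1,\dots,z_{2K}$ in $V$.

Let $A_i$ be the set of neighbors of the $i$th vertex of $Y$ that lie in windows $X$ with $X\to Y$. Let $w^Y$ be the word that lists $A_1$ a total of $\Delta d$ times, then does the same for $A_2$, and so on. Its length is at most $K\Delta^2d\le2K^{1.4}$. Likewise, each source contributes at most $2K^{1.4}$ letters to all the words $w^Y$ together.

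Map each source $X$ into its region by an independent copy $\psi_X$ of $\psi$, and let $u^Y$ be the image of $w^Y$. Put two positions of $u^Y$ in the same class if they come from the same source. Write $W^Y_X$ and $W^Y_X(I\times S)$ for the resulting quantities in Lemma~\ref{lemma:union}. Each set in $\B^Y$ has density at most $K^{-0.9}$ in the region of $X$. So if $X$ has $p_X(I)$ positions in $I$, then \eqref{eq:good} gives
\begin{equation}\label{eq:source}
\E\left[W^Y_X(I\times S)^2\right]\le K^{0.1}(2K)^{0.1}p_X(I)\,|S|K^{-0.9}\le2K^{-0.7}p_X(I)\,|S|.
\end{equation}
In particular $\sum_Y\E[(W^Y_X)^2]\le8K^{1.7}$ for each $X$. By Markov's inequality, with probability at least $1/2$ we have $W^Y_X\le K^{0.9}$ for all sinks $Y$. This event depends only on $\psi_X$. Condition each $\psi_X$ on its event. The maps remain independent, and the bound \eqref{eq:source} at most doubles.

\medskip\noindent\textbf{Embedding the sinks.}
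For each sink $Y$, apply Lemma~\ref{lemma:union} to $u^Y$ and $\B^Y$, with $\ell=\lceil\log n\rceil$ and $f(I\times S)=4K^{-0.7}|I||S|$. Here $F\le16K^{1.7}$, and the Cauchy--Schwarz inequality gives $\lambda\,T(\sigma,\lambda)\le\sqrt{2F}\le6K^{0.85}$. So with probability at least $1-n^{-5}$,
$$\lcs(u^Y,\B^Y)\le40\ell^2K^{0.9}+960\ell^4K^{0.85}\le K.$$
There are at most $n$ sinks, so in some outcome this holds for all of them. Lemma~\ref{lemma:greedy} then gives an increasing map from each sink $Y$ to its vertices $z_1,\dots,z_{2K}$ under which every edge of $G$ from a window $X$ with $X\to Y$ is red. This completes a red copy of $G$.
\end{proof}

\section{Random Matchings}\label{section:random}

We begin with the upper bound. In a random matching, two intervals of length $\sqrt n$ are joined by few edges, and then random shifts alone give an embedding. Geneson \cite{Geneson} earlier used the local lemma and bounds on cell occupancies to embed random permutations in dense matrices. The next lemma is an argument of the same kind for colorings with no blue triangle.

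\begin{lemma}\label{lemma:spread}
Let $G$ be an ordered graph on $n$ vertices, let $b=\lceil\sqrt n\rceil$, and let $a$ be a positive integer. Suppose that $G$ can be split into at most $b$ intervals, each with at most $b$ vertices, so that any two intervals are joined by at most $a$ edges. Then $r_<(G,K_3)\le128abn$.
\end{lemma}

\begin{proof}
Let $L=128an$, and fix a coloring on $[bL]$ with no blue triangle. As before, we may assume that all blue degrees are less than $n$. Split $[bL]$ into intervals $U_1<\dots<U_b$ of length $L$, and let $I_1<I_2<\cdots$ be the intervals of $G$.

Since $L\ge8b^2$, Lemma~\ref{lemma:clique} gives a random red clique of size $2b$ in $U_i$. Map $I_i$ to consecutive vertices of this clique, starting at a uniformly random one of its first $b$ vertices. Do this independently for each $i$. Edges inside $I_i$ become red, and a given vertex of $I_i$ lands on a given vertex of $U_i$ with probability at most $(4b/L)/b=4/L$.

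For $i\ne j$, let $A_{ij}$ be the event that some edge between $I_i$ and $I_j$ becomes blue. If there are $e_{ij}$ blue edges between $U_i$ and $U_j$, then $\Pr[A_{ij}]\le16ae_{ij}/L^2$. Since $\sum_je_{ij}\le Ln$, we get $\sum_j\Pr[A_{ij}]\le1/8$ for each $i$. By the local lemma, some outcome is a red copy of $G$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $M$ be chosen uniformly at random, either from all ordered matchings on $[n]$ or from those with interval chromatic number $2$. Then with high probability $r_<(M,K_3)=O(n^{3/2}\log n/\log\log n)$.
\end{theorem}

\begin{proof}
A matching with interval chromatic number $2$ is a bijection between the two halves of $[n]$. So in both models, $a\le n/4$ given disjoint pairs are all edges with probability at most $(4/n)^a$. Split $[n]$ into at most $b=\lceil\sqrt n\rceil$ intervals of length at most $b$. The probability that some two of them are joined by $a$ or more edges is at most
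$$b^2\cdot\frac{b^{2a}}{a!}\left(\frac4n\right)^a\le\frac{4n\cdot16^a}{a!}.$$
This tends to $0$ for $a=\lceil2\log n/\log\log n\rceil$. Now apply Lemma~\ref{lemma:spread}.
\end{proof}

We turn to the lower bound. The constructions in \cite{CFLS,BP,CLY} blow up one triangle-free graph at one scale. We superimpose random graphs at all dyadic scales, following Fox's construction of dense pattern-avoiding matrices \cite{Fox}. This creates triangles, which we remove by giving priority to the coarser scales. The analysis of the removal follows Erd\H{o}s's lower bound for $r(K_n,K_3)$ \cite{Erdos}.

Let $m=2^h$. For $0\le j\le h$, let $\D_j$ be the partition of $[m]$ into intervals of length $2^j$. Put $s=\lceil200h^2\sqrt m\rceil$ and $\rho=8h/s$. Let $R_0,\dots,R_h$ be independent random graphs, where $R_j$ has vertex set $\D_j$. If $|\D_j|\ge s$, each pair is an edge of $R_j$ independently with probability $\rho$. Otherwise $R_j$ is empty. We need two routine properties, whose proof is in Appendix~\ref{section:appendix}.

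\begin{lemma}\label{lemma:sparse}
With probability tending to $1$ as $h\to\infty$, the following hold for every $j$.
\begin{itemize}
\item[(i)] The maximum degree of $R_j$ is at most $6\rho m2^{-j}$.
\item[(ii)] For all nonnegative integer-valued functions $x$ and $y$ on $\D_j$,
$$\sum_{(P,P')}x(P)y(P')\le12\rho\|x\|_1\|y\|_1+4h\big(\|x\|_1\|y\|_\infty+\|x\|_\infty\|y\|_1\big),$$
where the sum is over the ordered pairs that are adjacent in $R_j$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemma:intervals}
For every sufficiently large $h$ there is a triangle-free graph $H$ on $[m]$, where $m=2^h$, such that among any $300h^3\sqrt m$ or more pairwise disjoint nonempty intervals, some two are completely joined in $H$.
\end{lemma}

\begin{proof}
We define triangle-free graphs $H_j$ on $\D_j$ for $j=h,h-1,\dots,0$. The graph $H_h$ is a single vertex. To get $H_j$ from $H_{j+1}$, first replace each interval by its two halves, and each edge by the four edges between the corresponding halves. This creates no triangle. Then go through the edges of $R_j$ in a fixed order, adding each one unless it would create a triangle. Let $H=H_0$. Intervals that are adjacent in some $H_j$ are completely joined in $H$.

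We claim that with positive probability no $H_j$ has an independent set of size $s$. Fix $j$ and $U\subseteq\D_j$ with $|U|=s$. For $i\ge j$, call two intervals \emph{$i$-adjacent} if they are contained in adjacent vertices of $R_i$. The ends of every edge of $H_j$ are $i$-adjacent for some $i\ge j$. Call a pair $X,X'\in U$ \emph{closed} if, for some $i,i'\ge j$, some $Z\in\D_j\setminus U$ is $i$-adjacent to $X$ and $i'$-adjacent to $X'$. The set of closed pairs does not depend on the edges of $R_j$ inside $U$. If $U$ is independent in $H_j$, then every edge of $R_j$ inside $U$ was rejected. Its ends then have a common neighbor in $H_j$, which lies outside $U$, so the pair is closed.

Assume that (i) and (ii) hold. We count the closed pairs arising from given $i\le i'$. For $P\in\D_i$, let $x(P)$ be the number of members of $U$ inside $P$, and let $y(P)$ be the number of members of $U$ that are $i'$-adjacent to $P$. The count is at most the sum in (ii) for $R_i$. Clearly $\|x\|_1=s$ and $\|x\|_\infty\le2^i$. By (i), the neighbors of a vertex of $R_{i'}$ cover at most $6\rho m$ points of $[m]$. So $\|y\|_\infty\le6\rho m$ and $\|y\|_1\le6\rho sm2^{-i}$. The count is therefore at most
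$$72\rho^2s^2m+48h\rho sm\le5000h^2m.$$
Summing over $i$ and $i'$, there are at most $5000(h+1)^2h^2m\le s^2/5$ closed pairs. So at least $s^2/4$ pairs of $U$ are not closed.

It follows that the probability that (i) and (ii) hold and $U$ is independent in $H_j$ is at most $(1-\rho)^{s^2/4}\le m^{-2s}$. There are at most $(h+1)m^s$ choices of $j$ and $U$, so the claim follows from Lemma~\ref{lemma:sparse}.

Finally, take at least $300h^3\sqrt m\ge(h+1)s$ disjoint intervals. Enclose each in the smallest member of $\bigcup_j\D_j$ that contains it. An interval either equals its enclosing interval, when that is a single point, or contains its two middle points. So the enclosing intervals are distinct. Some $s$ of them lie in the same $\D_j$, and two of these are adjacent in $H_j$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $M$ be chosen uniformly at random from all ordered matchings on $[n]$. Then with high probability $r_<(M,K_3)=\Omega(n^{3/2}/(\log n)^{13/2})$.
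\end{theorem}

\begin{proof}
Let $b=\lceil4\sqrt{n\log n}\rceil$. By \cite[Lemma 2.2]{CFLS}, with high probability $M$ has an edge between any two disjoint intervals of length at least $b$. Assume that it does. Let $k=\lfloor n/(2b)\rfloor$, and let $m=2^h$ be the largest power of two with $300h^3\sqrt m\le k$. Take $H$ from Lemma~\ref{lemma:intervals}. Split $[mb]$ into $m$ consecutive blocks of length $b$. Color a pair blue if its blocks are adjacent in $H$, and red otherwise. There is no blue triangle.

Suppose that there is a red copy of $M$. Split the first $2kb$ vertices of $M$ into intervals $J_1<\dots<J_{2k}$ of length $b$. Let $X_i\subseteq[m]$ be the smallest interval containing the indices of all blocks that meet the image of $J_{2i}$. No block meets the images of both $J_{2i}$ and $J_{2i+2}$, since it would then contain more than $b$ vertices. So $X_1,\dots,X_k$ are disjoint, and some $X_i$ and $X_j$ are completely joined in $H$. But then an edge of $M$ between $J_{2i}$ and $J_{2j}$ is blue, a contradiction. Hence
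$$r_<(M,K_3)>mb=\Omega\left(\frac{k^2b}{(\log n)^6}\right)=\Omega\left(\frac{n^{3/2}}{(\log n)^{13/2}}\right).\qedhere$$
\end{proof}

\section{Permutation Matrices}\label{section:matrices}

For matrices, the polynomial size of $L$ in Theorem~\ref{thm:maps} costs only logarithmic factors in the exponent. This is because of the following result.

\begin{lemma}[Cibulka and Kyn\v{c}l {\cite[Theorem 1.5]{CK}}]\label{lemma:ck}
Let $u$ be a positive integer and let $q\in(1/u,1)$. If a permutation matrix $P$ has $\ex_P(u)<qu^2$, then $c_P\le2u^3u^{\lceil-\log u/\log q\rceil}$.
\end{lemma}

\begin{theorem}\label{thm:fh}
The maxima of $c_P$ and of $s_P$ over all $k\times k$ permutation matrices $P$ are both $2^{k^{1/2+o(1)}}$.
\end{theorem}

\begin{proof}
The lower bounds are due to Fox \cite{Fox}, and Cibulka \cite{Cibulka} proved that $s_P\le2.88c_P^2$. So it suffices to bound $c_P$ from above.

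Fix $\eta\in(0,0.1)$, let $k$ be large, and take $\psi\colon[k]\to[L]$ from Theorem~\ref{thm:maps}. Let $u=2L$ and $\delta=k^{-1/2-2\eta}$. Consider a $u\times u$ matrix with at most $\delta u^2/2$ zeros. Keep $L$ rows that each have at most $\delta u$ zeros. Let $d=\lceil12\delta k\rceil$. By \eqref{eq:tail}, and since $L2^{-d}<1$, we can choose $2k$ columns in which each of these rows has at most $d$ zeros. Let $B_c\subseteq[L]$ be the set of rows with a zero in the $c$th chosen column. Then $\mu(\B)\le d$.

Suppose that the one in column $i$ of $P$ lies in row $\pi(i)$. Let $w$ consist of $d$ copies of $\pi(1)$, then $d$ copies of $\pi(2)$, and so on. By \eqref{eq:good},
$$\E\left[\lcs(\psi(w),\B)^2\right]\le k^\eta(2k)^\eta\cdot kd\cdot d=O(k^{2-2\eta}).$$
So $\lcs(\psi(w),\B)\le k$ for some outcome of $\psi$. Lemma~\ref{lemma:greedy}, with $A_i=\{\psi(\pi(i))\}$ and $\Delta=1$, now shows that the matrix contains $P$.

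Thus $\ex_P(u)<(1-\delta/2)u^2$, and Lemma~\ref{lemma:ck} gives
$$\log c_P=O\big((\log u)^2/\delta\big)=O\big(k^{1/2+2\eta}(\log k)^2\big),$$
with implicit constants depending only on $\eta$. Since $\eta$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{Future Work}\label{section:future}

The main remaining problem is to find the exponent of the worst matching. Theorem~\ref{thm:fh} shows that for permutation matrices the worst case has the same exponent as the typical case. We expect the same here.

\begin{conjecture}
Every ordered matching $M$ on $n$ vertices has $r_<(M,K_3)\le n^{3/2+o(1)}$.
\end{conjecture}

By Theorem~\ref{thm:lower} this would be best possible. Our method falls well short of it. A good map on $K$ points needs $K^C$ host vertices for a very large $C$, so we can afford to use such maps only on short windows.

For random matchings with interval chromatic number $2$, Theorem~\ref{thm:upper} and \cite{CLY} leave the exponent between $4/3$ and $3/2$. The proof of Theorem~\ref{thm:lower} does not apply to them, because the two intervals found by Lemma~\ref{lemma:intervals} may come from the same side of the matching. It would be interesting to know whether the exponent for this class is strictly less than $3/2$.

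\appendix

\section{Random Graph Estimates}\label{section:appendix}

\begin{proof}[Proof of Lemma~\ref{lemma:sparse}]
Both statements are trivial when $R_j$ is empty, so we consider only those $j$ with $|\D_j|=m2^{-j}\ge s$. Then $6\rho|\D_j|\ge48h$. By \eqref{eq:tail}, a given vertex violates (i) with probability at most $m^{-48}$. There are fewer than $2m$ vertices in all, so (i) holds with high probability.

For nonempty $\mathcal P,\mathcal Q\subseteq\D_j$, inequality \eqref{eq:tail} shows that the number of edges with one end in $\mathcal P$ and the other in $\mathcal Q$ exceeds $6\rho|\mathcal P||\mathcal Q|+2h(|\mathcal P|+|\mathcal Q|)$ with probability at most $m^{-2(|\mathcal P|+|\mathcal Q|)}$. There are at most $m^{a+b}$ choices with $|\mathcal P|=a$ and $|\mathcal Q|=b$. So the probability that this happens for some $j$, $\mathcal P$, and $\mathcal Q$ is $O(h/m^2)$. Otherwise, the number of adjacent ordered pairs in any $\mathcal P\times\mathcal Q$ is at most
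$$12\rho|\mathcal P||\mathcal Q|+4h(|\mathcal P|+|\mathcal Q|).$$
Apply this to $\mathcal P=\{P:x(P)\ge a\}$ and $\mathcal Q=\{P:y(P)\ge b\}$. Summing over the integers $1\le a\le\|x\|_\infty$ and $1\le b\le\|y\|_\infty$ gives (ii).
\end{proof}

\end{document}
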